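\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thr}{Theorem}[section]
\newtheorem{prp}[thr]{Proposition}
\newtheorem{lmm}[thr]{Lemma}
\newtheorem{crl}[thr]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thr]{Definition}
\newtheorem{rmr}[thr]{Remark}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Ev}{Ev}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\newcommand{\cC}{\mathbb C}
\newcommand{\cF}{\mathbb F}
\newcommand{\cH}{\mathbb H}
\newcommand{\cN}{\mathbb N}
\newcommand{\cQ}{\mathbb Q}
\newcommand{\cR}{\mathbb R}
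\newcommand{\cZ}{\mathbb Z}
\newcommand{\lH}{\mathcal H}
\newcommand{\lK}{\mathcal K}
\newcommand{\lM}{\mathcal M}
\newcommand{\lN}{\mathcal N}
\newcommand{\lO}{\mathcal O}
\newcommand{\lT}{\mathcal T}
\newcommand{\lY}{\mathcal Y}
\newcommand{\gk}{\mathfrak k}
\newcommand{\gp}{\mathfrak p}
\newcommand{\gB}{\mathfrak B}
\newcommand{\sL}{\mathsf L}
\newcommand{\sM}{\mathsf M}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\vi}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\ts}{\otimes}

\begin{document}
\title[Twisted Higgs bundles for classical groups]{A recursion formula for twisted Higgs bundles for the classical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a recursion formula for the Poincar\'e series of the moduli stacks of semistable twisted Higgs bundles for the classical real and complex groups, in every rank and every genus $g\ge1$. The twisting line bundle has even degree greater than $2g-2$. The asymptotic invariants of the recursion are products of two quadratic multiple Dirichlet series, and we determine them explicitly. As a consequence we obtain the equivariant Betti numbers of the spaces of maximal surface group representations in $\Sp(2n,\cR)$ for all $n$.
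\end{abstract}

\maketitle

\section{Introduction}
The aim of this paper is to compute the Betti numbers of the moduli stacks of twisted Higgs bundles for the classical groups. For $\GL(n,\cC)$ a formula was conjectured by Mozgovoy \cite{mozgovoy}, who showed that, granting a polynomiality assumption, it solves the ADHM recursion of Chuang, Diaconescu, and Pan \cite{cdp}. On the level of Betti numbers that formula is now a theorem \cite{schiffmann,ms,mellit,mo}. We prove a finite recursion formula (Theorem \ref{main1}) that covers the orthogonal and symplectic groups and the classical real forms, among them $\GL(n,\cR)$, $\Sp(2n,\cR)$ and $\mathrm O(p,q)$. The group $\GL(n,\cR)$, with the square of the canonical bundle as the twist, gives the equivariant Betti numbers of a basic family of higher Teichm\"uller spaces, the spaces of maximal representations in $\Sp(2n,\cR)$ (Corollary \ref{maximal}).

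Our recursion has the same shape as the ADHM recursion. Wall-crossing expresses the Higgs invariants through asymptotic invariants (Theorem \ref{recursion}), and these have to be computed by other means. For $\GL(n,\cC)$ the asymptotic invariants are sums of products of zeta-functions of the curve. For us they count complete flags of quadratic bundles, and they are built from the quadratic Weyl group multiple Dirichlet series of type $A$. The coefficients of these series come from intersection cohomology with coefficients in nontrivial local systems, and there is no Euler product from which to read off their weights.

The central result of the paper is an explicit formula for these weights (Theorem \ref{main2}). The functional equations and the residues of a multiple Dirichlet series determine it only up to a Laurent polynomial, whose degree grows with the genus. We remove this ambiguity by a Lefschetz type theorem (Proposition \ref{lefschetz}): as a rational function of the weight variable $y$, the series is regular at $y=0$. The proof combines Artin vanishing with the fact that baby Verma modules over a small quantum group have simple socles. The series is then recovered from its Euler characteristic by a partial fraction expansion in $y$.

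To our knowledge, the published computations of Betti numbers for the real groups concern small rank, see \cite{gothen_u21,ww} for $\mathrm U(2,1)$ and \cite{ac} for $\mathrm{PSp}(4,\cR)$. The connected components of the spaces of maximal symplectic representations were counted in \cite{gothen_components,ggm}. Many of our tools are not new. The reduction to chains and the wall-crossing for chains follow Garc\'ia-Prada, Heinloth, and Schmitt \cite{ghs,gh}. Self-dual wall-crossing was developed by Young \cite{young} and Bu \cite{bu}, and the use of an auxiliary section goes back to Thaddeus \cite{thaddeus}. Quadratic Weyl group multiple Dirichlet series were constructed by Chinta and Gunnells \cite{cg}, and we use their description by perverse sheaves due to Sawin \cite{sawin}. Their functional equations and residues are studied in \cite{cg,sw,dipp}. The factorization in Proposition \ref{factor} is of the kind predicted by Jacquet and proved for $\GL(3)$ by Chinta and Offen \cite{co}. We prove the versions of these three facts that we need.

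We do not treat the canonical twist, twists of odd degree, or exceptional groups. Our formulas sum over the Stiefel--Whitney classes, and they describe the cohomology of the moduli stacks and not of the coarse moduli spaces.

\section{Preliminaries}
\subsection{Weight series}
Let $X$ be a smooth projective complex curve of genus $g\ge1$ with canonical bundle $K$. For a mixed complex $F$ on a variety $U$ we put
$$[U,F]=\sum_{i,k}(-1)^i\dim\gr^W_kH^i_c(U,F)\,y^k,\qquad [U]=[U,\cQ],\qquad q=y^2.$$
The class $[U]$ extends to stacks of finite type with affine stabilizers and takes values in $\cQ(y)$. We have
$$J:=[\Jac X]=(1-y)^{2g},\qquad Z(t):=\sum_{k\ge0}[\Sym^kX]t^k=\frac{(1-yt)^{2g}}{(1-t)(1-qt)}.$$
The classes of the stacks of semistable vector bundles are given by the recursion of Harder and Narasimhan \cite{hn}. If a stack $U$ is smooth of dimension $m$ and has pure cohomology, then its Poincar\'e series is $t^{2m}[U]|_{y=-1/t}$.

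An identity between finitely many classes can be checked by spreading out and counting points over all extensions of a suitable finite field. In such arguments $q$ denotes the order of the field and $J$ the class number. We always assume that $q\equiv1\pmod4$, that $X$ has a rational point, and that the $2$-torsion of $\Jac X$ is rational.

\subsection{Flags of subsheaves}
\begin{lmm}\label{laumon}
Let $F_k\subset\dots\subset F_1$ be a flag of subbundles, $\rk F_a=r_a$. Consider the spaces of flags $C_k\subset\dots\subset C_1$ of subsheaves $C_a\subset F_a$ of full rank, and let $t_a$ record the length of $F_a/C_a$. The generating series of their classes is
$$\prod_{a=1}^k\prod_{j=1}^{r_a}Z\Big(q^{r_a-j}\prod_{b\ge a,\ r_b\ge j}t_b\Big).$$
\end{lmm}
\begin{proof}
Put $C_1$ in Hermite normal form with respect to a local basis adapted to the flag. At a rational point there are $\prod_jq^{k_j(r_1-j)}$ lattices with diagonal exponents $k_j$, and for them $F_b/(C_1\cap F_b)$ has length $\sum_{j\le r_b}k_j$. The product over all points gives the factors with $a=1$. Now repeat the argument for the flag $(C_1\cap F_b)_{b\ge2}$.
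\end{proof}

\subsection{Chains}
A \emph{chain} $C$ is a collection of vector bundles $C_a$, almost all zero, with maps $\vi:C_a\to C_{a-1}$. The index $a$ runs over $\cZ$ or over $\cZ+\frac12$. The vertices with $|a|\le\frac12$ are called central. The dual chain is given by $(C^*)_a=(C_{-a})^*$.

A \emph{self-dual} chain is a chain with a symmetric or alternating isomorphism $C\simeq C^*$. It is called orthogonal or symplectic accordingly. Equivalently, it consists of the terms with $a\ge0$ and a symmetric or alternating form on $C_0$ or $C_{1/2}$. The form on $C_0$ is perfect, while the form on $C_{1/2}$ is arbitrary. Chains without such a structure are called \emph{plain}. The type $\ga$ of a chain consists of the ranks $r_a$, the degrees $d_a$, and one of the labels plain, orthogonal, symplectic.

For $s\in\cR$ we say that $C$ is $s$-semistable if the underlying plain chain is semistable for the slope $\sum(d_a+sar_a)/\sum r_a$. We denote by $\lM_\ga^s$ the stack of $s$-semistable chains of type $\ga$.

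\section{Invariants of Higgs moduli stacks}
\subsection{Twisted Higgs bundles for the classical groups}
Let $L$ be a line bundle of even degree $\ell>2g-2$, and fix a square root of $L$. Let $\Gamma$ be $0$ or $\cZ/2$. We consider graded bundles $E=\bigoplus_{i\in\Gamma}E_i$ of degree zero with a field $\vi:E_i\to E_{i-1}\ts L$. Such pairs are the $L$-twisted Higgs bundles for $\GL(n,\cC)$ and $\mathrm U(p,q)$. For the other classical groups we fix $j\in\Gamma$ and two signs $\sigma,\sigma'$, and we add a perfect pairing $Q$ on $E$ that pairs $E_i$ with $E_{j-i}$ and satisfies
$$Q(v,w)=\sigma Q(w,v),\qquad Q(\vi v,w)=\sigma'Q(v,\vi w).$$
This gives the following groups.
$$\begin{array}{l|cccc}
(\sigma,\sigma')&(+,+)&(-,+)&(+,-)&(-,-)\\\hline
\Gamma=0&\GL(n,\cR)&\mathrm U^*(2n)&\mathrm O(n,\cC)&\Sp(2n,\cC)\\
\Gamma=\cZ/2,\ j=0&\mathrm O(p,q)&\Sp(p,q)&\mathrm O(p,q)&\Sp(p,q)\\
\Gamma=\cZ/2,\ j=1&\Sp(2n,\cR)&\SO^*(2n)&\SO^*(2n)&\Sp(2n,\cR)
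\end{array}$$
Such an object is semistable if the Higgs bundle $(E,\vi)$ is semistable. Fix one of these groups and the ranks and degrees of the $E_i$, and let $\lH$ be the stack of semistable objects.

\begin{thr}\label{main1}
The stack $\lH$ is smooth and has pure cohomology, so its Poincar\'e series is $t^{2\dim\lH}[\lH]|_{y=-1/t}$. The class $[\lH]$ is given by formula \eqref{eq:chains}, by the finite recursion of Theorem \ref{recursion}, and by the explicit initial values of Theorem \ref{main2}. These depend on $X$ and $L$ only through $g$ and $\ell$.
\end{thr}

Let us prove the first assertion here. Let $\gk,\gp\subset\End E$ be the bundles of infinitesimal automorphisms and of allowed Higgs fields. The obstruction space $\cH^2(\gk\to\gp\ts L)$ is a direct summand of the dual of the space of Higgs bundle maps $E\to E\ts KL^{-1}$. It vanishes by semistability, so $\lH$ is smooth.

The stack $\lH$ is a union of components of the fixed locus of a finite group acting on the stack of semistable Higgs bundles. By Luna's finiteness theorem \cite{luna}, its good moduli space is finite over Nitsure's moduli space \cite{nitsure}, and hence proper over the Hitchin base. Good moduli space morphisms preserve purity \cite[Theorem 1.1]{kinjo}. So the direct image of $\cQ_\lH$ on the Hitchin base is pure. Since $\cC^*$ contracts the base, $H^i(\lH)$ is the stalk of this complex at the origin and has weights $\le i$. It has weights $\ge i$ by smoothness.

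\subsection{Reduction to chains}
Let $n=\rk E$ and $\tau=n^{-2}$. A \emph{weight type} is a finitely supported collection of ranks and degrees $(r_{a,i},d_{a,i})$, where $a\in\cR$, $|a|<n$, $i\in\Gamma$, with the following properties.
\begin{enumerate}
\item The sums over $a$ are the rank and the degree of $E_i$.
\item If there is a pairing, the pieces $(a,i)$ and $(-a,j-i)$ have equal ranks and opposite degrees.
\item The sums $\sum d_{a,i}$ and $\sum ar_{a,i}$ vanish on each orbit of $(a,i)\mapsto(a-1,i-1)$.
\end{enumerate}
Twisting the piece of weight $a$ by $L^{-a}$ turns each orbit into a type of chains. If the weights are not in $\frac12\cZ$, we first translate them into $\cZ$. An orbit preserved by the duality gives a self-dual type, whose central form is induced by $Q$ or $Q(\vi\,\cdot,\cdot)$. From each pair of distinct dual orbits we choose one and regard it as a plain type. If there is no pairing, all orbits are plain.

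For a graded bundle of a given weight type, the bundles $\gk$ and $\gp$ are graded by the change of weight. The Euler characteristics of their graded pieces are given by the Riemann--Roch formula.

\begin{prp}
We have
\begin{equation}\label{eq:chains}
[\lH]=\sum q^{\chi(\gp^{>-1}\ts L)-\chi(\gk^{>0})}\prod_\ga[\lM_\ga^{\ell-\tau}],
\end{equation}
where the sum runs over weight types and the product over the associated types of chains. Only finitely many terms are nonzero.
\end{prp}
\begin{proof}
We single out a filtration of the kind considered by Simpson \cite{simpson}, using an optimization in the style of Kempf \cite{kempf}. Let $(E,\vi)$ be semistable. A decreasing $\cR$-filtration $F$ of $E$ by subbundles is called admissible if $\vi F^a\subset F^{a-1}\ts L$. Put
$$\Psi(F)=\sum_a\Big(a\deg\gr^a-\frac\tau2a^2\rk\gr^a\Big).$$
The degrees of subbundles of $E$ are bounded above. For a given flag, the admissible weights form one of finitely many closed polyhedra. Hence $\Psi$ attains its maximum at some $F$. For a graded $\vi$-invariant subbundle $I\subset\gr E$ put
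$$d_\tau(I)=\sum_a(\deg I^a-\tau a\rk I^a).$$
Raising the weights of $I$ slightly keeps the filtration admissible, and so does a shift of all weights. Therefore
\begin{equation}\label{eq:opt}
d_\tau(I)\le0\text{ for all }I,\qquad d_\tau(\gr E)=0.
\end{equation}

Conversely, assume \eqref{eq:opt} and let $F'$ be admissible. It induces a filtration of $\gr^aE$ by subbundles, with quotients $G^{a,b}$. Saturation can only increase degrees, so
$$\Psi(F')\le\Psi(F)+\sum_{a,b}(b-a)(\deg G^{a,b}-\tau a\rk G^{a,b})-\frac\tau2\sum_{a,b}(b-a)^2\rk G^{a,b}.$$
The filtration of $\gr E$ by the value of $b-a$ is $\vi$-invariant, so the first sum is $\le0$. Thus exactly one admissible filtration satisfies \eqref{eq:opt}. By uniqueness it is $\Gamma$-graded and self-dual.

Since $\deg E=0$, we have $\sum a\rk\gr^a=0$. Suppose that two consecutive weights differ by more than $1$. Then the corresponding $F^a$ is $\vi$-invariant and gives a direct summand of $\gr E$. This implies $\deg F^a=\tau\sum_{b\ge a}b\rk\gr^b>0$, which contradicts semistability. So all weights satisfy $|a|<n$, and hence $\tau\sum|a|\rk\gr^a<1$.

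Now \eqref{eq:opt} says precisely that $\gr E$ has a weight type and that its chains are $(\ell-\tau)$-semistable. It also gives $\deg I\le0$ for all $I$. So any such graded object is a semistable Higgs bundle, and so is any filtered object with this associated graded. The stack of these filtered objects is an iterated torsor under the graded pieces of the complex $\gk^{>0}\to\gp^{>-1}\ts L$. Their second hypercohomology vanishes because $\gr E$ is semistable. This proves \eqref{eq:chains}. The sum is finite because the graded objects lie in the bounded family $\lH$.
\end{proof}

\subsection{Maximal representations}
\begin{crl}\label{maximal}
Let $g\ge2$ and $G=\Sp(2n,\cR)$, and let $R\subset\Hom(\pi_1X,G)$ be the space of representations with Toledo invariant $n(g-1)$. Then the Poincar\'e series of $H^*_G(R,\cQ)$ is given by Theorem \ref{main1} for the group $\GL(n,\cR)$ and $\ell=4g-4$.
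\end{crl}
\begin{proof}
The Cayley correspondence \cite{ggm} identifies the stack of maximal semistable $G$-Higgs bundles with the stack $\lH$ for $\GL(n,\cR)$ and $L=K^2$. The topological stack of solutions of Hitchin's equations maps both to $\lH$ and to $[R/G]$. By the non-abelian Hodge theorem, these maps are homeomorphisms on the coarse spaces, and they embed the stabilizers as maximal compact subgroups. By the Kempf--Ness retraction (see \cite{rs} for real groups), for each of the three stacks the stalk of the direct image of $\cQ$ on the coarse space is the cohomology of the classifying space of the stabilizer of the closed point. So both maps induce isomorphisms on cohomology.
\end{proof}

\section{Recursion formula}
We first set up the wall-crossing for chains. Then we introduce the asymptotic invariants and show that they determine all the classes $[\lM^s_\ga]$.

\subsection{Stability conditions}
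A stability parameter $\zeta=(\kappa_a,\al_a)$ defines the slope
$$\mu(C)=\frac{\sum_a(\kappa_ad_a+\al_ar_a)}{\sum_a\kappa_ar_a}.$$
For self-dual chains we require $\kappa_{-a}=\kappa_a$ and $\al_{-a}=-\al_a$. We use three regimes.
\begin{enumerate}
\item[(A)] All chains. Here $\kappa_a=1$ and $\al_a=sa$ with $s>2g-2$.
\item[(B)] \emph{Lefschetz chains}, for which every $\vi^{2a}:C_a\to C_{-a}$, $a>0$, is generically an isomorphism. Here all $\kappa_a\ge0$, some central $\kappa_a$ is positive, and $\al$ is arbitrary.
\item[(C)] Chains for which $C_a\to C_{a-1}$ is injective for $a>0$ and generically surjective for $a<1$. Here $\kappa_0=1$ or $\kappa_{\pm1/2}=\frac12$, the other $\kappa_a$ vanish, $\al_a>2g-2$ for $a\ge1$, and $\al_a\le0$ for $a\le-1$.
\end{enumerate}
A subobject of $C$ is a subchain $I$ such that $I$ and $C/I$ belong to the regime. In regime (C) the generic fibre consists of a central vector space with a flag of subspaces and a flag of quotients, and subobjects correspond to subspaces.

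In each regime the denominator of the slope is modular on the lattice of subobjects and the numerator is supermodular. So Harder--Narasimhan filtrations exist, and they are self-dual for self-dual chains. Let $\lM_\ga^\zeta$ be the stack of semistable objects. The \emph{size} of $\ga$ is the total rank in regime (A), and the rank $n$ of the central terms in regimes (B) and (C).

For a Lefschetz chain and $a\ge0$, let $P_a$ be the kernel of $\vi^{2a+1}$ on $C_a$. Then $\deg P_a\ge d_a-d_{-a-1}$, and $C$ is generically the direct sum of the subchains generated by the $P_a$.

\begin{lmm}\label{bounded}
If $\ga$ is fixed and $\zeta$ lies in a compact set, then the semistable objects form a bounded family. If $\al_a=sa$ in regime (A) or (C), then the Harder--Narasimhan slopes of all the bundles $C_a$ are $O(\sqrt s)$ as $s\to\infty$.
\end{lmm}
\begin{proof}
For every decreasing $\cR$-filtration of a semistable object we have
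$$\sum_tt\,\big(\mu(\gr^t)-\mu(C)\big)\sum_a\kappa_a\rk\gr^tC_a\le0.$$
In regime (A) apply this to the Harder--Narasimhan filtrations of the bundles $C_a$, indexed by slope. These are preserved by $\vi$. In regime (C) apply it to the filtration induced by the Harder--Narasimhan filtration of $C_0$ or $C_{1/2}$. The sum $\sum_tt\rk\gr^tC_a$ equals $d_a$ in regime (A). In regime (C) it is $\ge d_a$ for $a>0$ and $\le d_a$ for $a<0$. So the largest absolute value $\nu$ of a slope satisfies $\nu^2\le c(1+\nu+|\al|)$, where $c$ depends only on $\ga$. In regime (C) the other terms, or their duals, are subsheaves of fixed degree in the central term or its dual.

In regime (B) a subbundle of $P_a$ generates a subobject, so its slope is bounded above. Hence the $P_a$ are bounded. Finally, $C_b$ contains $\bigoplus_{a\ge|b|}P_a$ with bounded colength.
\end{proof}

\subsection{Wall-crossing}
For plain chains $A,B$ let $\Ext^2(B,A)$ be the second hypercohomology of the complex of sheaves
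\begin{equation}\label{eq:complex}
\bigoplus_a\mathcal Hom(B_a,A_a)\to\bigoplus_a\mathcal Hom(B_a,A_{a-1}).
\end{equation}

\begin{lmm}\label{ext}
In each regime, if $A,B$ are semistable and $\mu(A)\ge\mu(B)$, then $\Ext^2(B,A)=0$.
\end{lmm}
\begin{proof}
In regime (B) the generic fibres are sums of interval modules centered at $0$. There are no extensions between nested intervals, so \eqref{eq:complex} is generically surjective, and the claim follows.

In general, $\Ext^2(B,A)^*$ consists of the maps $\psi:A_{a-1}\to B_a\ts K$ commuting with $\vi$. In regime (A) the image of a nonzero $\psi$ is a quotient of $A$. Regarded as a subchain of $B$, it has slope larger by $s-(2g-2)>0$. This is impossible.

In regime (C) consider the map of chains $\theta=\vi\psi=\psi\vi:A\to B\ts K$. If $\psi\ne0$ then $\theta\ne0$, by the injectivity and surjectivity of the maps $\vi$. Let $I$ be the quotient object of $A$ and $I'$ the subobject of $B$ defined by the coimage and the image of $\theta$ on the central generic fibre. Let $r$ be their central rank. At the central vertices we have $\deg I'_a\ge\deg I_a-(2g-2)r$. Moreover $\rk I'_a\ge\rk I_{a-1}$ for $a\ge1$, and $\rk I'_a\le\rk I_a$ for $a\le-1$. Therefore
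\begin{equation}\label{eq:gain}
r\big(\mu(I')-\mu(I)\big)\ge-(2g-2)r+\sum_{a\ge1}\al_a(\rk I_{a-1}-\rk I_a)>0,
\end{equation}
because the differences of ranks are nonnegative and add up to $r$. This contradicts semistability.
\end{proof}

By Lemma \ref{bounded}, a segment of parameters meets only finitely many walls for $\ga$. Let $\zeta_0$ be a point of the segment and let $\zeta$ be a nearby point. An object is $\zeta_0$-semistable if and only if its Harder--Narasimhan factors for $\zeta$ all have the same $\zeta_0$-slope. For a self-dual type $\ga$ this gives the wall-crossing formula
\begin{equation}\label{eq:wall}
[\lM_\ga^{\zeta_0}]=\sum q^{-\chi(\ga_1,\dots,\ga_k;\ga_0)}[\lM^\zeta_{\ga_0}]\prod_{i=1}^k[\lM_{\ga_i}^\zeta].
\end{equation}
The sum runs over the decompositions $\ga=\ga_0+\sum_i(\ga_i+\ga_i^*)$, where $\ga_0$ is self-dual and the $\ga_i$ are plain, have $\zeta_0$-slope zero, and have strictly decreasing positive $\zeta$-slopes. For a plain type the formula is the same, with $\ga=\sum\ga_i$, with equal $\zeta_0$-slopes and strictly decreasing $\zeta$-slopes, and without $\ga_0$.

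To define the exponent, take the complex \eqref{eq:complex} for the associated graded chain. Then $\chi$ is the Euler characteristic of its part that strictly raises the $\zeta$-slope and, in the self-dual case, is compatible with the form. It is given by the Riemann--Roch formula. This part has no second hypercohomology by Lemma \ref{ext}. So each Harder--Narasimhan stratum is an iterated torsor under vector bundle stacks over the product of the semistable stacks, which proves \eqref{eq:wall}.

Formula \eqref{eq:wall} expresses the difference of the classes $[\lM_\ga^\zeta]$ for two parameters of the same regime through classes of smaller size. The next lemma connects different regimes.

\begin{lmm}\label{limit}
Let $\al_a=sa$, and let $\ga$ be any type in regime (A) or a self-dual type in regime (C). For $s\gg0$ the semistable objects are exactly the Lefschetz chains that are semistable in regime (B) for the same $\kappa$ and $\al=0$. For a plain type this is understood after a translation of the indices.
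\end{lmm}
\begin{proof}
Let $c=\sum ar_a/\sum r_a$ and $\wt I=\sum(a-c)\rk I_a$. The coefficient of $s$ in $\mu(I)-\mu(C)$ is a positive multiple of $\wt I$. Let $C$ be semistable. Its generic fibre is a sum of interval modules. If they are not all centered at $c$, then one of them, say $[b,a]$, has its center above $c$. The kernel of $\vi^{a-b+1}$ on $C_a$ then generates a subobject with $\wt I>0$. By Lemma \ref{bounded} this kernel and its images have degrees $O(\sqrt s)$. So $I$ is destabilizing if $s$ exceeds some $s_0$ that depends only on $\ga$.

Thus for $s>s_0$ all semistable objects are Lefschetz chains centered at $c$. Their subobjects satisfy $\wt I\le0$, with equality exactly for the subobjects of regime (B). After enlarging $s_0$, Lemma \ref{bounded} gives $\mu(I)\le\mu(C)-1$ whenever $C$ is semistable and $\wt I<0$. So for a given chain the set of $s>s_0$ for which it is semistable is open and closed. For a given Lefschetz chain and very large $s$, semistability is clearly equivalent to semistability in regime (B).
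\end{proof}

Let $\ga$ be a self-dual type in regime (C) with $r_{b-1}-r_b\ge2$ for some $b\ge1$. Define $\ga_e$ by inserting a new term
$$C_b\subset C'\subset C_{b-1},\qquad\rk C'=r_b+1,\qquad\deg C'=d_b-e,$$
together with its dual. We keep the names and the parameters of the old vertices, and we denote the parameters of the two new vertices by $\pm\al'$.

\begin{lmm}\label{small}
If $e\gg0$, then formula \eqref{eq:wall} holds on the segment $0\le\al'\le2g-1$ for $\ga_e$ and for all the types that arise from it by iterating \eqref{eq:wall}.
\end{lmm}
\begin{proof}
For bounded $\al$, semistability bounds the central terms independently of the degrees of the other terms. There are at most $n$ iterations. So the old terms of all the chains that occur lie in a bounded family independent of $e$. Let $A,B$ be two graded factors that occur. Degrees are additive and torsion sheaves have nonnegative degree. So the torsion-free quotient of $B'/B_b$ is either zero or a line bundle of degree $\le-e$. For $e\gg0$ there is no nonzero map from $A_{b-1}$ to its twist by $K$. In the proof of Lemma \ref{ext}, the map $\theta$ therefore sends the generic fibre of $A_{b-1}$ into that of $B_b$. So \eqref{eq:gain} holds with the sum over the old vertices, the contribution of the new vertices being nonnegative.
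\end{proof}

\subsection{Asymptotic invariants}
For $d\in\cN^n$ let $\lT_d$ be the stack of \emph{quadratic flags}. These are flags of locally free sheaves $V_1\subset\dots\subset V_n$ with $\rk V_i=i$ and $\deg V_i=-d_i$, together with a form $Q\in H^0(\Sym^2V_n^*)$ that is generically nondegenerate on every $V_i$. We use the variables $u_i=x_i/x_{i+1}$ and define the asymptotic invariants
$$T_n=\sum_{d\in\cN^n}[\lT_d]\prod_{i=1}^n(u_i^2/q)^{d_i}.$$
Let $T_n^\circ$ be the same series for flags of subbundles. By Lemma \ref{laumon},
\begin{equation}\label{eq:sat}
T_n=T_n^\circ\prod_{1\le i<j\le n}Z\big(x_i^2/qx_j^2\big).
\end{equation}

\subsection{Recursion formula}
\begin{thr}\label{recursion}
Every class $[\lM_\ga^\zeta]$ is computed by the following finite recursion from the coefficients of the series $T_n$ and $Z(t)$ and from the classes of the stacks of semistable vector bundles.
\end{thr}
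\begin{proof}
In each regime we use induction on the size, so that \eqref{eq:wall} allows us to change $\zeta$ freely. By Lemma \ref{limit}, regime (A) reduces to regime (B).

\emph{Step 1: plain types in regimes (B) and (C).} Suppose that $0<r_a<n$ for some $a$. If $a>0$, let $I$ be the subobject generated by the $P_b$ with $b\ge a$ in regime (B), or by $C_a$ in regime (C). If $a<0$, we only have to consider regime (C), and we let $I$ be given by the kernel of the map from the central term to $C_a$. The degrees entering $\mu(I)$ are bounded below in terms of $\ga$. So $I$ is destabilizing when $a\al_a\gg0$, and for such a parameter the class is zero.

Otherwise all the nonzero terms have rank $n$, and $\al$ plays no role. Terms at the ends of the chain with $\kappa_a=0$ do not affect stability, and they contribute the factors given by Lemma \ref{laumon}. After removing them we may work in regime (B). There we move $\kappa$ until it is supported at one central vertex. This leaves a stack of semistable vector bundles.

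\emph{Step 2: self-dual types in regime (B).} Move $\kappa$ until it is supported at the central vertices, and use Lemma \ref{limit} to pass to regime (C).

\emph{Step 3: complete flags.} In regime (C), let $\lN_\ga\subset\lM_\ga^\zeta$ be the substack where the $C_a$, $a\ge1$, are subbundles of the central term. Stability depends on these terms only through their generic fibres. So Lemma \ref{laumon} expresses the classes $[\lM_\ga^\zeta]$ and $[\lN_\ga]$ through each other. The sums are finite because the central terms are bounded.

Suppose that $r_{a-1}-r_a\le1$ for all $a\ge1$, and take $\al_a=sa$ with $s\gg0$. By Lemma \ref{limit} we get Lefschetz chains with $\rk P_a\le1$. In the symplectic case there are none if $n>0$. In the orthogonal case they have no nonzero isotropic subobjects, so they are all semistable. Their saturations are the quadratic flags of subbundles, with $d_n=0$ if the vertices are integral. So the class is given by \eqref{eq:sat} and Lemma \ref{laumon}.

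\emph{Step 4: partial flags.} For fixed $n$ we use descending induction on the number of distinct ranks. Let $m=r_{b-1}-r_b\ge2$. The classes for $\ga_e$ are known for $\al'=2g-1$. By Lemma \ref{small} they are known for $\al'=0$ if $e\gg0$.

For $\al'=0$ let $\lN'_{\ga,e}$ be the substack where the old terms are subbundles and $C'$ is arbitrary. Let $t'$ be the variable of the new vertex in Lemma \ref{laumon}. The generating series of the $[\lN'_{\ga,e}]$ is obtained from that of the $[\lM^\zeta_{\ga_e}]$ by dividing by all the factors in Lemma \ref{laumon} except $Z(t')$. Each of these factors involves an old variable. So $[\lN'_{\ga,e}]$ is a combination of classes $[\lM^\zeta_{\tilde\ga_{\tilde e}}]$, where $\tilde\ga$ and $e-\tilde e$ run over finite sets independent of $e$. It is therefore known for $e\gg0$.

For $\al'=0$ stability does not depend on $C'$, and $C'/C_b$ is any rank one subsheaf of degree $-e$ in the bundle $C_{b-1}/C_b$. Hence for $e\gg0$
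$$[\lN_\ga]=\frac{q-1}{J\,\big(q^{d_{b-1}-d_b+m(e+1-g)}-1\big)}\,[\lN'_{\ga,e}].$$
All the bounds used above are effective, so this is a finite recursion.
\end{proof}

\subsection{Solutions}
Define rational functions $S_N(x_1,\dots,x_N;y)$ by $S_0=S_1=1$ and
\begin{multline}\label{eq:S}
S_N=2^{-N}\sum_{\sigma\in\{\pm1\}^N}\prod_{i<j}\bigg(\frac{(x_i+\sigma_i\sigma_jx_j)^2}{x_ix_j}\bigg)^{g-1}\\
+2^{-2g-1}\sum_{i<j}\sum_{\eps=\pm1}\frac{y+y^{-1}-2}{\eta+\eta^{-1}-y-y^{-1}}\,R_{ij}^\eps\,S_{N-2}\big((x_k)_{k\ne i,j};\eta\big),
\end{multline}
where $\eta=\eps x_j/x_i$ and
$$R_{ij}^\eps=\bigg(\frac{(x_i-\eps x_j)^2}{x_ix_j}\bigg)^{g-1}\prod_{k\ne i,j}\frac{(x_ix_j-\eps x_k^2)^{2g}}{(x_ix_jx_k^2)^{g-1}(x_i^2-x_k^2)(x_j^2-x_k^2)}.$$
The following result completes the proof of Theorem \ref{main1}.

\begin{thr}\label{main2}
We have $T_n=2^{2gn}A_nA_{n-1}$, where $A_n$ is the expansion in $u_1,\dots,u_n$ of
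$$S_{n+1}(x_1,\dots,x_{n+1};y)\prod_{1\le i<j\le n+1}(x_i/x_j)^{g-1}.$$
\end{thr}

\section{Properties of the asymptotic invariants}
This section contains the proof of Theorem \ref{main2}. We define $A_n$ as a multiple Dirichlet series and prove the factorization of $T_n$. We then find the poles and residues of $A_n$ as a function of $y$, show that it is regular at $y=0$ and $y=\infty$, and compute its value at $y=1$.

\subsection{Multiple Dirichlet series}
Fix a point $o\in X$ and a local parameter at $o$. Let $Y_l$ be the variety of pairs $(A,D)\in\Jac X\times\Sym^lX$ with $\lO(D)\simeq A^2(lo)$. It is an \'etale cover of $\Sym^lX$ of degree $2^{2g}$. Rigidify $A$ at $o$, and let $\tilde Y_l\to Y_l$ be the $\cC^*$-torsor of sections of $A^2(lo)$ with divisor $D$.

Two such sections $a,b$ with disjoint divisors have a resultant $\langle a,b\rangle$. It lies in the Deligne pairing $\langle A^2(lo),B^2(l'o)\rangle\simeq\langle A,B\rangle^{\ts4}$, so its square roots form a double cover. For $\la\in\cN^n$ put $Y_\la=\prod Y_{\la_i}$ and $\tilde Y_\la=\prod\tilde Y_{\la_i}$. For $\beta\in(\cZ/2)^n$ let $\lK_\la^\beta$ be the rank one local system, on an open subset of $\tilde Y_\la$, defined by the square root of
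$$\prod_{i<n}\langle a_i,a_{i+1}\rangle\prod_ia_i(o)^{\beta_i}.$$
Put $\bar\la_i=\la_{i-1}+\la_{i+1}\bmod2$, with $\la_0=\la_{n+1}=0$. If $\bar\la=\beta$, then $\lK_\la^\beta$ descends to $Y_\la$. Let $\sL_\la^\beta$ be its intermediate extension, normalized to be perverse of weight zero. We define $A_0=A_{-1}=1$ and
$$A_n=2^{-2gn}\sum_{\la\in(2\cN)^n}[Y_\la,\sL^0_\la]\,u^\la.$$
By Poincar\'e duality, $A_n$ is invariant under $y\mapsto y^{-1}$.

Over a finite field, let $\chi_b$ be the quadratic character of the double cover $z^2=b$. For even $\la$ the trace of Frobenius on $\lK^0_\la$ is $\prod_i(D_i,D_{i+1})$, where $(D,D')=\chi_b(D)$ for a section $b$ with divisor $D'$. This symbol depends only on the divisors, since $\lO(D)$ is a square. It is symmetric by quadratic reciprocity.

\subsection{Factorization}
Let $\lY_d$ be the stack of tuples $(L_i,\delta_i)_{i\le n}$, where $L_i$ is a line bundle of degree $d_i$ and $\delta_i$ is a nonzero section of $L_i^2$. It is smooth of dimension $2\sum d_i$. Taking $L_i=\det V_i^*$ and the discriminants of $Q|_{V_i}$ defines a map $\pi:\lT_d\to\lY_d$. Let $\lY_d^\circ$ be the open substack where $\prod\delta_i$ has simple zeros.

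\begin{lmm}\label{smallness}
The stack $\lT_d$ is smooth of dimension $2\sum d_i$, and the map $\pi$ is projective and small. It is finite \'etale over $\lY_d^\circ$, and the number of points in a fibre there is
\begin{equation}\label{eq:fibre}
\prod_{i<n}\ \prod_{p:\ \delta_i(p)=0}\big(1+\chi_{\delta_{i-1}\delta_{i+1}}(p)\big),\qquad\delta_0=1.
\end{equation}
\end{lmm}
\begin{proof}
The Gram--Schmidt process gives inclusions $\Lambda_i\subset V_i\subset\Lambda_i^*$, where $\Lambda_i=\bigoplus_{j\le i}(L_{j-1}L_j)^{-1}$ carries the diagonal form with entries $\delta_{j-1}\delta_j$. This embeds $\lT_d$ as a closed substack of a product of Quot schemes over $\lY_d$. So $\pi$ is projective.

Near a point $p$, choose an orthogonal basis $e_j$ of the generic fibre such that $e_1\wedge\dots\wedge e_j$ generates $\det V_j$. Then $V_j=V_{j-1}+\lO_p(e_j+z)$, where $z\in V_{j-1}^*/V_{j-1}$ satisfies $Q(z)+\delta_j/\delta_{j-1}\in\lO_p$. If $\delta_{j-1}$ is a unit, then $z=0$. If $\delta_i$ has a simple zero and the other discriminants are units, then for $j=i+1$ we have $z=ce_i/\delta_i$ with $c^2+\delta_{i-1}\delta_{i+1}=0$ at $p$. This proves the statement about $\lY_d^\circ$.

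A quadratic flag is a bundle for the group $G=\prod_{i\le n}\GL_i$ with a section of the representation
$$R=\bigoplus_{i<n}\Hom(\cC^i,\cC^{i+1})\oplus\Sym^2(\cC^n)^*$$
that lies generically in the open orbit. The stabilizers in this orbit are finite. So the tangent complex $\mathfrak g\to R$ is generically an isomorphism and has no second hypercohomology. Thus $\lT_d$ is smooth, and its dimension is $2\sum d_i$ by the Riemann--Roch formula.

For smallness we show that the part of $\lT_d\times_{\lY_d}\lT_d$ lying over the complement of $\lY_d^\circ$ has dimension less than $\dim\lT_d$. Two flags in the same fibre differ at finitely many points $p_1,\dots,p_k$. The relative position at $p_j$ is a nonzero coweight $\mu^{(j)}$ of $\prod\SL_i$. We stratify the fibre product by these coweights. The tangent complex of a stratum, relative to the positions of the points, is formed by the intersections of the two lattices in $\mathfrak g$ and in $R$. It is again generically an isomorphism. So the stratum is smooth of dimension
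$$\dim\lT_d+\sum_j\big(1-\Delta(\mu^{(j)})\big),\qquad\Delta(\mu)=\frac12\sum_\omega|\omega(\mu)|-\sum_{\al>0}|\al(\mu)|,$$
where $\omega$ runs over the weights of $R$ and $\al$ over the roots of $G$. (The number $\Delta$ is the monopole dimension of \cite{gw}.)

For $t\ge1$ let $k_i^\pm(t)$ be the number of entries of $\pm\mu_i$ that are at least $t$. Writing each absolute value as a sum over $t$, we find
$$\Delta(\mu)=\sum_{t\ge1}B\big(k_1^+(t),\dots,k_n^+(t),k_n^-(t),\dots,k_1^-(t)\big),$$
where $B(k)=\sum k_i^2-\sum k_ik_{i+1}$ is the positive definite form of type $A_{2n}$. Hence $\Delta(\mu)\ge1$. Equality means that only $t=1$ contributes and that the argument of $B$ is a root. Since every $\mu_j$ has trace zero, there is then an $i\ge1$ such that $\mu_j=0$ for $j\le i$ and $\mu_j=(1,0,\dots,0,-1)$ for $j>i$.

This is the relative position of the two flags at a simple zero of $\delta_i$. So $\prod\delta_j$ has a simple zero on a general element of the intersection of the two lattices in $R$. The tangent complex of a stratum has no second hypercohomology after any twist, so the maps from the stratum to the stacks of jets at given points are smooth. Since the discriminant $\prod\delta_j$ is reduced on $R$, the general point of each component of a stratum of dimension $\dim\lT_d$ lies over $\lY_d^\circ$.
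\end{proof}

\begin{prp}\label{factor}
We have $T_n=2^{2gn}A_nA_{n-1}$.
\end{prp}
\begin{proof}
Let $\lY'_d$ parametrize the points of $\lY_d$ together with decompositions $\operatorname{div}\delta_i=M_i+M_i'$ into effective divisors, where $M_n=0$. This stack is smooth and finite over $\lY_d$. Expand the product \eqref{eq:fibre}. By Lemma \ref{smallness}, the number of points of $\lT_d$ is the sum over $\lY'_d$ of the traces on the intermediate extension of the local system with trace
\begin{equation}\label{eq:trace}
\prod_{i<n}\chi_{\delta_{i-1}\delta_{i+1}}(M_i).
\end{equation}

Fix the divisors. The choices of $(L_j,\delta_j)$ form a torsor under the group of quadratic characters $\xi$ of $\Pic X$. This group has order $2^{2g+1}$, and each choice has two automorphisms. Twisting $\delta_j$ by $\xi$ multiplies \eqref{eq:trace} by $\xi(M_{j-1}+M_{j+1})$, where $M_0=M_{n+1}=0$. This factor is the trace on a local system defined on all of $\lY_d'$, so the same rule holds for the intermediate extension. The sum over all choices therefore vanishes unless every $\lO(M_{j-1}+M_{j+1})$ is a square. By descending induction on $j$, this means that all $\lO(M_i)$ are squares, and then so are all $\lO(M_i')$. In this case the sum is $2^{2gn}$ times the trace at any one choice.

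We may thus take $\delta_i=m_im_i'$, where $m_i,m_i'$ are sections of squares with divisors $M_i,M_i'$. The symbols $(M_i,M_{i+1})$ occur twice in \eqref{eq:trace} and cancel. What remains is
$$\prod_{i<n}(M_i,M'_{i+1})(M_i',M_{i+1}).$$
This is the trace on $\lK^0_\la\boxtimes\lK^0_{\la'}$ for the two alternating sequences of divisors
$$(\dots,M'_{n-2},M_{n-1},M'_n),\qquad(\dots,M_{n-2},M'_{n-1}),$$
of lengths $n$ and $n-1$. Intermediate extension commutes with \'etale pullback and with exterior products, so the traces agree everywhere. By the twisting argument above, the trace on $\sL^0_\la$ depends only on the divisors. So $A_n$ is the sum of these traces over the tuples of divisors whose classes are squares. The formula follows.
\end{proof}

\subsection{Functional equations and residues}
Let $s_i$ be the transposition of $x_i$ and $x_{i+1}$. It sends $u_i$ to $u_i^{-1}$ and $u_{i\pm1}$ to $u_iu_{i\pm1}$. Put
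$$D(u)=(1-qu^2)(1-u^2/q),\qquad\lO_i=\cQ(y)[u_i][\![u_j:j\ne i]\!].$$

\begin{lmm}\label{last}
We have $D(u_n)T_n\in\lO_n$ and
$$(1-qu_n^2)T_n\big|_{u_n^2=1/q}=\frac{q^{1-g}J}{q-1}\,T_{n-1}\prod_{i<n}Z\big(x_i^2/qx_n^2\big).$$
\end{lmm}
\begin{proof}
Fix a quadratic flag of subbundles ending in $V=V_{n-1}$, and a line bundle $N$ of degree $d_{n-1}-d_n<1-g$. Consider the extensions $V_n$ of $N$ by $V$ together with an extension of the form. The pairing with $V$ defines an element $b\in H^0(N^{-1}\ts V^*/V)$, for which there are $q^{2d_{n-1}}$ choices. For each $b$ the remaining choices form a torsor under $H^0(N^{-2})$. This gives $q^{2d_n+1-g}$ choices in total. For each $b$ at most one of them is degenerate, and it exists if and only if $Q^{-1}(b,b)$ is regular. The number of such $b$ does not depend on $N$. So for $d_n\gg0$ the coefficient of $T_n^\circ$ is
$$\frac J{q-1}\big(q^{2d_n+1-g}c-c'\big),$$
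where $c$ is the coefficient of $T^\circ_{n-1}$ and $c'$ does not depend on $d_n$. Now apply \eqref{eq:sat}.
\end{proof}

\begin{lmm}\label{middle}
For $i<n$ we have $D(u_i)^2T_n\in\lO_i$ and $s_iT_n=u_i^{4-4g}T_n$.
\end{lmm}
\begin{proof}
Write $u=u_i$ and $w=u^2/q$, and fix the degrees $d_j$, $j\ne i$. Consider a quadratic flag with $V_i$ omitted, and let $U=V_{i+1}/V_{i-1}$. The generic fibre of $U$ is a quadratic plane, being identified with the orthogonal complement of $V_{i-1}$ in $V_{i+1}$. The choices of $V_i$ are the anisotropic rank one subsheaves of $U$. Let $E_U(u)=\sum w^{-\deg N}$ be the sum over all rank one subsheaves $N\subset U$. We claim that $D(u)E_U$ is a Laurent polynomial and that
\begin{equation}\label{eq:eis}
E_U(u)=u^{4g-4-2\deg U}E_U(u^{-1}).
\end{equation}
If $U$ is locally free, then
$$E_U=\sum_{N\in\Pic X}\frac{q^{h^0(U\ts N^{-1})}-1}{q-1}\,w^{-\deg N},$$
and the claim follows from the Riemann--Roch formula and Serre duality, applied with $N\mapsto\det U\ts N^{-1}K^{-1}$. If $U$ has torsion $U_0$ of length $l$, then
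$$E_U=E_{U/U_0}\cdot q^l\sum_{N_0\subset U_0}u^{-2\deg N_0},$$
and the claim follows from the self-duality of the lattice of subsheaves of $U_0$. After multiplication by $w^{d_{i-1}}$, equation \eqref{eq:eis} is exactly the required functional equation. It remains to sum over the flags and to remove the isotropic $N$.

The bundle $V_{i+1}\cap V_{i-1}^\perp$ has bounded colength in $U$, and its line subbundles of positive degree are isotropic. So if the plane is not split, there is an anisotropic $N$ of bounded degree. Hence there are only finitely many such flags, and each of them contributes $E_U$.

In the split case, order the two isotropic lines. Let $N_\pm\subset U$ be the corresponding saturated subsheaves and put $k=\deg N_+$. For the same reason as before, there are finitely many flags with given $k$. The group of ideles acts on the flags, through $(t,t^{-1})$ on the two isotropic lines. This action preserves all local invariants and the sum $\deg N_++\deg N_-$, and it changes $k$ by an arbitrary integer. So the total contribution of the isotropic $N$ for given $k$ has the form $c_+w^{-k}+c_-w^k$ for all $k\in\cZ$.

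Let $E_k$ be the total contribution of all $N$ for given $k$. For $\pm k\gg0$ the bundle $U/U_0$ is a direct sum of two line bundles, and we get
$$E_k=a_\pm w^{-|k|}+a'_\pm(q^2w)^{|k|},$$
where $D(u)a_\pm$ and $D(u)a'_\pm$ are Laurent polynomials. Define the sum over $k\in\cZ$ of such sequences by summing the geometric tails as rational functions. This sum is linear and commutes with $u\mapsto u^{-1}$. It vanishes on the sequences $w^{\pm k}$, and it agrees with the usual sum when the latter converges $u$-adically. Hence the total anisotropic contribution is the regularized sum of the $E_k$. It satisfies \eqref{eq:eis}, and its denominator divides $D(u)^2$.
\end{proof}

\begin{prp}\label{poles}
The series $A_n\prod_{i<j\le n+1}D(x_i/x_j)$ is a polynomial in $u_1,\dots,u_n$ and $y^{\pm1}$. We have $s_iA_n=u_i^{2-2g}A_n$ for all $i\le n$, and
\begin{equation}\label{eq:res}
(1-qu_n^2)A_n\big|_{u_n^2=1/q}=2^{-2g}\,\frac{q^{1-g}J}{q-1}\,A_{n-2}\prod_{i<n}Z\big(x_i^2/qx_n^2\big).
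\end{equation}
\end{prp}
\begin{proof}
By Proposition \ref{factor} and the last two lemmas, induction on $n$ shows that $A_n$ lies in the fraction field of $\lO_i$. We also have $T_{n+1}|_{u_{n+1}=0}=2^{2g(n+1)}A_n^2$. So $(D(u_i)A_n)^2\in\lO_i$ for all $i\le n$, by Lemma \ref{middle}. The ring $\lO_i$ is normal, and therefore $D(u_i)A_n\in\lO_i$.

The same lemma gives the functional equation up to a sign. To find the sign, put $u_j=0$ for $j\ne i$. We obtain $A_1(u_i)$, and $2^{2g}A_1(u)$ is the even part of $Z(u/y)+(2^{2g}-1)(1-u)^{2g-2}$. So the sign is positive.

The series $A_n\prod D(x_i/x_j)$ lies in every $\lO_i$, and $s_i$ multiplies it by $u_i^{-2-2g}$. So its support is a subset of $\cN^n$ that is stable under an affine action of the Weyl group. Applying the longest element shows that the support is finite. Finally, \eqref{eq:res} follows from Lemma \ref{last} after division by $A_{n-1}$.
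\end{proof}

\subsection{A Lefschetz theorem}
Let $j$ be the inclusion of the open subset of $Y_\la$ where the divisors do not contain $o$. This subset is affine. Put $\sM_\la^\beta=j_!j^*\sL^\beta_\la$. If $\bar\la\ne\beta$, we regard $\sL^\beta_\la$ and $\sM^\beta_\la$ as twisted perverse sheaves on $Y_\la$.

We need the description of these sheaves by the small quantum group $\mathfrak u$ of $\mathfrak{sl}_{n+1}$ at a primitive fourth root of unity. Its positive and negative parts are the Nichols algebra $\gB$ of Cartan type $A_n$ with $q_{ii}=q_{i,i+1}q_{i+1,i}=-1$. This algebra has Hilbert series \cite{ad}
$$h(u)=\prod_{1\le i<j\le n+1}(1+x_i/x_j).$$
Locally on $X$, the sheaves $\sL^0_\la$ form a factorization algebra, and the families $\sL^\beta=(\sL^\beta_\la)_\la$ and $\sM^\beta=(\sM^\beta_\la)_\la$ are factorization modules over it at $o$. We use the theorem of Bezrukavnikov, Finkelberg, and Schechtman \cite{bfs}, in the form \cite[Section 29]{gl} that allows small roots of unity (see also \cite{ks}). It states that \emph{the category of perverse factorization modules at $o$ is equivalent to the category of weight modules over $\mathfrak u$, and that $\sM^\beta$ and $\sL^\beta$ correspond to the baby Verma module and the simple module with a highest weight congruent to $\beta$ modulo $2$}. This has three consequences.
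\begin{enumerate}
\item The family $\sM^\beta$ has finite length. Its composition factors are the families $\sL^{\beta+\bar\nu}$, pushed forward by adding $\nu\cdot o$ to the divisors, for certain $\nu\in\cN^n$. The value $\nu=0$ occurs once.
\item The socle of $\sM^\beta$ is simple, and every $\sL^{\beta'}$ occurs as such a socle. Indeed, $\gB$ is a finite-dimensional braided Hopf algebra, so its socle is the line of top degree. A baby Verma module is free of rank one over $\gB$, so every nonzero submodule contains this line. Thus the socle is the simple module with the same lowest weight.
\item The character of $\sM^\beta$ is $h(u)$, and the character of $\sL^0$ is $1$.
\end{enumerate}
Let $\Ev$ denote the average over all sign changes $u_i\mapsto\pm u_i$.

\begin{lmm}\label{euler}
We have $A_n|_{y=1}=\Ev\big(h(u)^{2g-2}\big)$.
\end{lmm}
\begin{proof}
Let $e_\nu$ be the Euler characteristic of the stalk of $\sL^0_\nu$ at $\nu\cdot o$. Stratifying by the multiplicity of $o$, we write the class of $\sL^0$ as a combination of the classes of the families $\sM^{\bar\nu}$ with coefficients $e_\nu$. Taking characters gives $\sum e_\nu u^\nu=h(u)^{-1}$. By factorization, the Euler characteristic of any stalk of $\sL^0_\la$ is the product of the numbers $e_\nu$ over the points of the divisor. The integral of this function over the symmetric powers of $X$, with respect to the Euler characteristic, has generating series $h(u)^{-\chi(X)}$. Finally, the cover $Y_\la$ has degree $2^{2gn}$.
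\end{proof}

\begin{prp}\label{lefschetz}
As a rational function of $y$ over $\cQ(u_1,\dots,u_n)$, the series $A_n$ is regular at $y=0$.
\end{prp}
\begin{proof}
For $\beta\in(\cZ/2)^n$ define
$$f_\beta=\sum_{\bar\la=\beta}[Y_\la,\sL_\la^\beta]u^\la,\qquad m_\beta=\sum_{\bar\la=\beta}[Y_\la,\sM_\la^\beta]u^\la.$$
The weight filtrations of the sheaves $\sM^\beta_\la$ are compatible with factorization, because the sheaves $\sL^0_\la$ are pure of weight zero. So they define a filtration of $\sM^\beta$ by submodules, and its quotients are semisimple by purity. Let $w_\beta$ be the lowest weight. By (2), the part of weight $w_\beta$ is the socle. It is $\sL^{\beta'}$ for some $\beta'$, shifted by some $\nu$. By (1) we obtain
\begin{equation}\label{eq:socle}
m_\beta=y^{w_\beta}\Big(u^\nu f_{\beta'}+y\sum_{\beta''}c_{\beta\beta''}f_{\beta''}\Big),\qquad c_{\beta\beta''}\in\cZ[u,y].
\end{equation}

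By Artin's theorem, $H^i(Y_\la,\sM^\beta_\la)=0$ for $i<0$. Since $Y_\la$ is proper, the weights of $H^i(Y_\la,\sM_\la^\beta)$ are at least $i+w_\beta$. So every coefficient of $m_\beta$ has order at least $w_\beta$ in $y$. In particular, $m_\beta$ belongs to the domain $\cQ[\![u]\!](\!(y)\!)$. Let $\val$ be the $y$-adic valuation on the fraction field of this domain. We have shown that $\val m_\beta\ge w_\beta$.

The matrix of the linear system \eqref{eq:socle} is the identity modulo $u$. So all the $f_\beta$ belong to this fraction field. Choose $\beta'$ with minimal $\val f_{\beta'}$. By (2) it corresponds to the socle of some $\sM^\beta$. Then \eqref{eq:socle} gives $\val m_\beta=w_\beta+\val f_{\beta'}$, and hence $\val f_{\beta'}\ge0$. Thus $\val f_0\ge0$. The same holds for $A_n=2^{-2gn}\Ev(f_0)$. On rational functions, $\val$ is the order of vanishing at $y=0$.
\end{proof}

\begin{rmr}
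The individual coefficients of $A_n$ have poles of unbounded order at $y=0$. Proposition \ref{lefschetz} says that all the cohomology below the middle degree is accounted for by the poles of the generating function.
\end{rmr}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $N=n+1$ and define $S_N=A_n\prod_{i<j}(x_j/x_i)^{g-1}$. By Proposition \ref{factor}, it is enough to show that these functions satisfy \eqref{eq:S}.

By Proposition \ref{poles}, $S_N$ is symmetric in $x_1,\dots,x_N$. Regard it as a rational function of $y$. It is invariant under $y\mapsto y^{-1}$, so by Proposition \ref{lefschetz} it is regular at both $0$ and $\infty$. Its poles are therefore simple and lie at the points $y=\eta^{\pm1}$, where $\eta=\eps x_j/x_i$, $i<j$.

Substitute $y=\eta$ in \eqref{eq:res}, with $(i,j)=(n,n+1)$, and use the symmetry of $S_N$. We obtain, for all $i<j$,
$$(1-y^2/\eta^2)S_N\big|_{y=\eta}=2^{-2g}\,\frac{\eta+\eta^{-1}-2}{\eta-\eta^{-1}}\,R_{ij}^\eps\,S_{N-2}\big((x_k)_{k\ne i,j};\eta\big).$$
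On the other hand,
$$\frac{1-y^2/\eta^2}{\eta+\eta^{-1}-y-y^{-1}}\bigg|_{y=\eta}=\frac2{\eta-\eta^{-1}}.$$
So the two sides of \eqref{eq:S} have the same residue at $y=\eta$, and by invariance also at $y=\eta^{-1}$. Their difference has no poles and is therefore independent of $y$. It vanishes at $y=1$ by Lemma \ref{euler}.
\end{proof}

\section{Examples}
\subsection{The series \texorpdfstring{$A_1$ and $A_2$}{A1 and A2}}
Put
$$\Phi(u)=\frac{(y+y^{-1}-2)\,u\,(1-u)^{2g-2}}{(1-yu)(1-u/y)}.$$
Formula \eqref{eq:S} gives
$$A_1(u)=\Ev\big((1+u)^{2g-2}\big)+2^{-2g-1}\big(\Phi(u)+\Phi(-u)\big),$$
in agreement with the expression used in the proof of Proposition \ref{poles}. With $a=u_1$ and $b=u_2$ we get
\begin{multline*}
A_2=\Ev\Big(\big((1+a)(1+b)(1+ab)\big)^{2g-2}\Big)+2^{-2g-1}\sum_{\eps=\pm1}\bigg(\frac{\Phi(\eps a)(1-\eps ab^2)^{2g}}{(1-b^2)(1-a^2b^2)}\\
+\frac{\Phi(\eps b)(1-\eps a^2b)^{2g}}{(1-a^2)(1-a^2b^2)}-\frac{\Phi(\eps ab)(a-\eps b)^{2g}}{(1-a^2)(1-b^2)}\bigg).
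\end{multline*}
For example, the coefficient of $a^2b^2$ gives the dimensions of $H^i(Y_{(2,2)},\sL^0_{(2,2)})$ for $-2\le i\le2$. They are
$$8,\ 24,\ 32,\ 24,\ 8\quad(g=1),\qquad32,\ 256,\ 3008,\ 256,\ 32\quad(g=2).$$

\subsection{\texorpdfstring{$\GL(2,\cR)$}{GL(2,R)}}
The chains in \eqref{eq:chains} are the semistable orthogonal bundles of rank $2$ and the quadratic line bundles $\lT_d$ with $0\le d<\ell/2$. All the strata have codimension zero. The Poincar\'e series of $\lH$ is
\begin{multline*}
\frac12\bigg(\frac{(1+t)^{2g}}{1-t^2}+\frac{(1-t)^{2g}}{1+t^2}\bigg)+(2^{2g}-1)\big((1+t)^{2g-2}+(1-t)^{2g-2}\big)\\
+\sum_{0\le d<\ell/2}\bigg(P_t(\Sym^{2d}X)+(2^{2g}-1)\binom{2g-2}{2d}t^{2d}\bigg).
\end{multline*}
For $g\ge2$ and $\ell=4g-4$ the constant term is $3\cdot2^{2g}+2g-4$. This is Gothen's number of maximal components for $\Sp(4,\cR)$ \cite{gothen_components}.

\subsection{\texorpdfstring{$\GL(4,\cR)$}{GL(4,R)}}
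The graded objects in \eqref{eq:chains} are the orthogonal chains with rank vectors $(4)$, $(1,2,1)$, $(2,2)$, $(1,1,1,1)$, and the direct sums of chains with rank vectors $(1,1)$ and $(2)$. For the rank vector $(2,2)$, Step 4 of the recursion leads to $T_2=2^{4g}A_2A_1$ with $u_2\ne0$. Thus $\Sp(8,\cR)$ is the first case of Corollary \ref{maximal} whose recursion involves quadratic bundles of rank two with nonconstant discriminant, and for these the full series $A_2$ is needed.

\end{document}
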